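\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ent}{ent}

\newtheorem{LEM}{Lemma}[section]
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{PROP}[LEM]{Proposition}
\newtheorem{COR}[LEM]{Corollary}
\theoremstyle{definition}
\newtheorem{REM}[LEM]{Remark}
\newtheorem{DEF}[LEM]{Definition}

\begin{document}
\title{Flops and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary equivalence $\Phi\colon \dD^b(X^+)\to \dD^b(X)$ for smooth projective varieties. We prove that either $\Phi$ is standard, or the twists by ample line bundles on $X$ and $X^+$ generate a group with a non-abelian free subgroup. Over $\mathbb{C}$, it follows that the group of auto-equivalences of $\dD^b(X)$ either contains such a subgroup or is virtually solvable. In the latter case the conclusion of the Bondal--Orlov reconstruction theorem holds for $X$.

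In particular, any derived equivalence that extends a flop, with fibers of any dimension, produces a free group of auto-equivalences which are trivial on a dense open set. All non-trivial elements of this group have positive categorical entropy.

The main tool is an asymptotic Riemann--Roch estimate for the total dimension of cohomology, with constants independent of the complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of derived categories in Birational Geometry goes back to two discoveries of A. Bondal and D. Orlov \cite{BO1,BO2}. If a smooth projective variety $X$ has ample or anti-ample canonical class, then every equivalence $\dD^b(X^+)\to\dD^b(X)$ is \emph{standard}, i.e. it is the composite of an isomorphism of varieties, a twist by a line bundle and a shift. On the other hand, many flops give non-standard equivalences, and conjecturally all flops of smooth varieties do.

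Already for the Atiyah flop, the failure of reconstruction is accompanied by a new symmetry of the category: flopping there and back is not the identity. A. Bodzenta and A. Bondal \cite{BB} identified this flop-flop functor with a spherical cotwist, for flops with fibers of dimension at most one over double points. They regard it as an instance of a general principle, by which functors of the Minimal Model Program are organised by homotopy types. For irreducible threefold flops the relevant space is a punctured sphere \cite{DW}, and the actions of fundamental groups that arise are known to be faithful in important cases \cite{HW,Sh}.

These results depend on tilting bundles for contractions of relative dimension one. For larger fibers, the functor defined by the fiber product need not be an equivalence \cite{Nam}. The flop-flop functor is not a reliable invariant either: for the Mukai flop of an even-dimensional projective space, the kernel can be twisted so that the functors in the two directions are mutually inverse (cf. \cite{ADM}).

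We show that the new symmetries are nevertheless unavoidable. They exist for every non-standard equivalence, in every dimension, and they always include a free group. We do not prove the conjecture that flops induce equivalences. Our results apply to each such equivalence, however it is constructed.

The precise statements are as follows.

\vspace{0.3cm}\noindent
\textbf{The alternative.}

Let $\Phi\colon \dD^b(X^+)\to\dD^b(X)$ be an equivalence and let $L$, $L^+$ be very ample line bundles on $X$, $X^+$. We have two auto-equivalences of $\dD^b(X)$:
\begin{equation}\label{eq_ab}
a=(-)\otimes L,\qquad b=\Phi\circ((-)\otimes L^+)\circ\Phi^{-1}.
\end{equation}
If $\Phi$ is standard, they commute. Our main result (Theorem \ref{thm_main}) is that \emph{if $\Phi$ is not standard, then there is an element $\Psi$ of the group $\langle a,b\rangle$ such that $a^m$ and $\Psi^{-1}a^m\Psi$ generate a free group of rank two, for all $m\gg0$.}

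Thus, for any smooth projective $X$, exactly one of the following holds: all equivalences $\dD^b(X^+)\to\dD^b(X)$ are standard, or two conjugates of a line bundle twist generate a free group of rank two. Over $\mathbb{C}$ we deduce the Tits alternative for $\Aut\dD^b(X)$ and for each of its subgroups that is normalised by an ample twist (Corollary \ref{cor_tits}).

The closest general results are due to D. Favero and K. Kawatani. Favero \cite{Fav} proved that $\Phi$ is standard if $b$ is. Kawatani \cite{Kaw} showed that $X$ has no non-trivial Fourier--Mukai partners if all its auto-equivalences are standard. By our theorem it suffices that $\langle a,b\rangle$ has no non-abelian free subgroup.

\vspace{0.3cm}\noindent
\textbf{Flops.}

Assume that $\Phi$ extends a birational map which is not an isomorphism. We obtain a free group of infinite rank in $\Aut \dD^b(X)$ which acts trivially over a dense open subset (Corollary \ref{cor_birational}). This is a form of the flop-flop phenomenon that no choice of $\Phi$ can remove. It also constrains the homotopy types envisaged in \cite{BB}. If the fundamental group of a space acts on $\dD^b(X)$ and its image contains ample twists from both sides of a flop, then this group contains a free group of rank two.

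If $\Phi$ is the flop functor defined by the fiber product, or any non-standard equivalence over the base of a flop with one-dimensional fibers, then $a^m$ and $b^m$ themselves are free generators (Corollary \ref{cor_flop}).

\vspace{0.3cm}\noindent
\textbf{Entropy.}

All elements of our free groups, except for conjugates of powers of the generators, have positive entropy in the sense of \cite{DHKK}. As a result, a complex variety has an auto-equivalence of positive entropy if and only if it has either a non-standard auto-equivalence or an automorphism of positive topological entropy (Corollary \ref{cor_entropy}). For varieties with finite Albanese morphism, the existence of auto-equivalences of positive entropy was settled by T. Yoshida \cite{Y2}.

K. Kikuta and A. Takahashi \cite{KT} conjectured that entropy is computed by the action on cohomology. Counterexamples were constructed by explicit calculations with spherical and $\PP$-twists \cite{Fan,Ou,Mat,BKim,Y1}. We show that the conjecture fails for $X$ as soon as one non-standard auto-equivalence acts trivially on cohomology, or one non-standard equivalence has a kernel with support of dimension $\dim X$ (Corollary \ref{cor_torelli}).

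\vspace{0.3cm}\noindent
\textbf{Balanced orbits.}

Free groups generated by two spherical twists were found by A. Keating \cite{Kea}, see also \cite{Vol,BKik}. We borrow from her work the idea of playing ping-pong with total dimensions of Ext-groups. In our situation there are no spherical objects, and nothing is known about the kernel of $\Phi$. We use only its support.

If an object has support of dimension $d$, then its twist by $L^m$ behaves like a sum of about $|m|^d$ zero-dimensional objects, up to an error of order $|m|^{d-1}$ (Proposition \ref{prop_RR}). The difficulty is that the next equivalence may spread the error over a set of larger dimension, where the next twist makes it dominant. This cannot happen along what we call a \emph{balanced orbit} of the support of the kernel. We prove that some element of $\langle a,b\rangle$ has such an orbit (Proposition \ref{prop_balanced}).

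\vspace{0.3cm}\noindent
\textbf{Appendix \ref{app_P}.} It contains the estimate for large twists of complexes on a projective space.

\vspace{0.3cm}\noindent
\textbf{Appendix \ref{app_std}.} We recall the Tits alternative for standard auto-equivalences.

\vspace{0.3cm}\noindent
\textbf{Notation.}

All functors are derived, unless stated otherwise, and points are closed points. Equivalences are exact and linear over the base field. For $E\in\dD^b(X)$, we put
$$
h(E)=\sum_j\dim H^j(X,E).
$$
This function is invariant under shifts, additive on direct sums and subadditive on exact triangles. Every variety comes with a very ample line bundle $\oO(1)$, and we write
$$
G=\oO\oplus\oO(1)\oplus\dots\oplus\oO(n),\qquad n=\dim X.
$$
Both $G$ and $G^\vee$ generate $\dD^b(X)$ as a thick subcategory. By \cite[Theorem 2.6]{DHKK}, the \emph{entropy} of $g\in\Aut\dD^b(X)$ equals
\begin{equation}\label{eq_ent}
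\ent(g)=\lim_{N\to\infty}\frac1N\log h(G\otimes g^NG).
\end{equation}
It is invariant under conjugation and vanishes for the identity.

\vspace{0.3cm}\noindent
\textbf{Assumptions.}

We work over an uncountable algebraically closed field $k$ of any characteristic (see Remark \ref{rem_field} for countable fields). Varieties denoted by $X$, $X^+$ and $X_i$ are smooth, projective, connected and of positive dimension.

\section{Cohomology of large twists}\label{sec_twists}

In this section we estimate $h(A\otimes E(m))$, where $A$ runs over a bounded family and $E$ is arbitrary. It is essential that the constants do not depend on $E$.

\subsection{Families of complexes and their supports}~\\

By a \emph{family} on $X$ we mean a perfect complex $\aA$ on $X\times T$, for a scheme $T$ of finite type over $k$. For $t\in T$, we denote by $\aA_t\in\dD^b(X)$ its restriction. The support of $\aA_t$ is the fiber of $\Supp\aA$ over $t$. The numbers $h(\aA_t)$ are bounded, because the push-forward of $\aA$ to $T$ is perfect.

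We use the following theorem of R. Thomason \cite[Theorem 3.15]{Th}. If $A$, $B$ are perfect complexes on a Noetherian scheme and $\Supp A\subset\Supp B$, then $A$ lies in the thick tensor ideal generated by $B$.

\begin{LEM}\label{lem_dom}
Let $\aA$ and $\bB$ be families on $X$ with the same base $T$. There exists a constant $C$ such that
$$
h(\aA_t\otimes E)\le C\,h(G\otimes\bB_t\otimes E),
$$
for all $E\in\dD^b(X)$ and all $t\in T$ with $\Supp\aA_t\subset\Supp\bB_t$.
\end{LEM}

\begin{proof}
By Noetherian induction, we may assume that $T$ is integral, and it suffices to prove the statement over some non-empty open subset of $T$. The image of $\Supp\aA\setminus\Supp\bB$ in $T$ is constructible. If it contains a non-empty open subset, then over this subset there is nothing to prove. Otherwise, we can shrink $T$ so that it is affine and $\Supp\aA\subset\Supp\bB$.

The pull-back of $G$ is a compact generator for the derived category of quasi-coherent sheaves on $X\times T$ \cite[Lemma 3.2.2]{VdB}. Hence it generates $\Perf(X\times T)$ as a thick subcategory \cite[Theorem 2.1.2]{BvdB}. It follows that the thick tensor ideal generated by $\bB$ is the thick subcategory generated by $G\otimes\bB$. By Thomason's theorem, $\aA$ is a direct summand of an iterated extension of finitely many, say $C$, shifts of $G\otimes\bB$. We restrict this presentation to $t$, tensor it with $E$ and use subadditivity of $h$.
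\end{proof}

For the family of skyscraper sheaves and the constant family $\oO_X$, we get
\begin{equation}\label{eq_point}
h(\oO_y\otimes E)\le C\,h(G\otimes E),\quad\textrm{for all } y\in X,\ E\in\dD^b(X).
\end{equation}

\subsection{An asymptotic Riemann--Roch estimate}~\\

For an irreducible closed subset $V\subset X$, we define the \emph{total rank of $E$ along $V$}:
$$
\rk_V(E)=\min_{y\in V}h(\oO_y\otimes E).
$$
By semicontinuity, the minimum is attained on a dense open subset of $V$.

\begin{PROP}\label{prop_RR}
Let $\aA$ be a family on $X$ and let $1\le d\le n$. There exist constants $c,C>0$ with the following property. Let $A=\aA_t$ have support of dimension at most $d$, let $E\in\dD^b(X)$ and $m\neq0$. Denote by $\rho$ the maximum of $\rk_V(E)$ over the $d$-dimensional irreducible components $V$ of $\Supp A$, with $\rho=0$ if there are none. Put $\sigma=h(G\otimes A\otimes E)$. Then
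$$
c|m|^d\rho-C|m|^{d-1}\sigma\ \le\ h(A\otimes E(m))\ \le\ C|m|^d\rho+C|m|^{d-1}\sigma.
$$
\end{PROP}

\begin{proof}
Put $Z=\Supp A$ and $W=H^0(X,\oO(1))$. Choose $d+1$ elements of $W$ without common zeros on $Z$. They define a morphism $\pi\colon U\to\PP^d$ on an open neighbourhood $U$ of $Z$, and $\pi|_Z$ is finite. Hence $F=\pi_*((A\otimes E)|_U)$ is an object of $\dD^b(\PP^d)$. The projection formula gives
$$
h(F(m))=h(A\otimes E(m)),\qquad \sum_{i=0}^d h(F(i))\le\sigma.
$$
In view of Lemma \ref{lem_P}, it suffices to show that
\begin{equation}\label{eq_rank}
c'\rho\le\rk_{\PP^d}(F)\le C'\rho,
\end{equation}
with positive constants that depend only on $\aA$ and $d$.

For $s\in W^d$, let $\kappa_s$ be the Koszul complex of the $d$ sections $s$. Objects $\aA_t\otimes\kappa_s$ form a family with base $T\times W^d$. Take a general point $p\in\PP^d$, and let $s$ be given by $d$ linear forms that define $p$. Put $B=A\otimes\kappa_s$. Its support is the finite set $Z\cap\pi^{-1}(p)$. Since $\pi^*\oO_p\simeq\kappa_s|_U$, we have
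$$
\rk_{\PP^d}(F)=h(\oO_p\otimes F)=h(B\otimes E).
$$

As $p$ is general, every point $y\in\Supp B$ lies on a $d$-dimensional component $V$ of $Z$ and satisfies $h(\oO_y\otimes E)=\rk_V(E)$. Object $B$ is an iterated extension of $h(B)$ shifts of such sheaves $\oO_y$. Thus $h(B\otimes E)\le h(B)\rho$. The numbers $h(B)$ are bounded in the family, which proves the second inequality in (\ref{eq_rank}).

Every $d$-dimensional component $V$ of $Z$ maps onto $\PP^d$, hence it contains a point $y\in\Supp B$. We apply Lemma \ref{lem_dom} to the families $\oO_y$ and $\aA_t\otimes\kappa_s$, with base $X\times T\times W^d$:
$$
\rk_V(E)\le h(\oO_y\otimes E)\le C''h(G\otimes B\otimes E)=C''(n+1)\,h(B\otimes E).
$$
The last equality holds because $B$ has finite support. This proves the first inequality in (\ref{eq_rank}).
\end{proof}

\section{Supports of Fourier--Mukai kernels}\label{sec_supports}

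We regard the support of the kernel of an equivalence as a correspondence and study its iterates. We introduce balanced orbits and show that every non-standard equivalence gives rise to an auto-equivalence with a balanced orbit.

\subsection{The correspondence of an equivalence}~\\

Let
$$
\Theta_0\colon\dD^b(X_0)\to\dD^b(X_1),\qquad\Theta_1\colon\dD^b(X_1)\to\dD^b(X_0)
$$
be mutually inverse equivalences. By Orlov's theorem \cite{Orl}, they are Fourier--Mukai functors. Their kernels are dual up to a shift and a twist by a line bundle \cite[Proposition 5.9]{Huy}. Hence they have the same support $S\subset X_0\times X_1$, which we call the \emph{support} of $\Theta_0$.

For a closed subset $Z\subset X_i$, we denote by $S(Z)\subset X_{1-i}$ the closed set of points that are related by $S$ to a point of $Z$. Thus $v\in S(x)$ if and only if $x\in S(v)$. We have $\Supp\Theta_i(\oO_x)=S(x)$.

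\begin{LEM}\label{lem_standard}
Every set $S(x)$ is non-empty and connected. If $S(x)=\{v\}$, then $S(v)=\{x\}$. Functor $\Theta_0$ is standard if and only if $S(x)$ is a point, for all $x\in X_0$.
\end{LEM}

\begin{proof}
Object $\Theta_i(\oO_x)$ has endomorphism algebra $k$ and no negative Ext-groups. Hence its support is non-empty and connected. If the support is a point $v$, then $\Theta_i(\oO_x)\simeq\oO_v[l]$, for some $l$ \cite[Lemma 4.5]{Huy}. Then $\Theta_{1-i}(\oO_v)\simeq\oO_x[-l]$, so $S(v)=\{x\}$. If this happens for all $x\in X_0$, then $l$ is locally constant \cite[Corollary 6.14]{Huy}, and $\Theta_0$ is standard by \cite[Corollary 5.23]{Huy}. The converse is clear.
\end{proof}

The support of a composite can be smaller than the composite of the supports. Inserting a large twist prevents this.

\begin{LEM}\label{lem_compose}
Let $\Theta\colon\dD^b(X_0)\to\dD^b(X_1)$ and $\Theta'\colon\dD^b(X_1)\to\dD^b(X_2)$ be equivalences with supports $S$ and $S'$. For $l\gg0$, the support of $\Theta'\circ((-)\otimes\oO(l))\circ\Theta$ is the composite correspondence $S'\circ S$.
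\end{LEM}

\begin{proof}
Let $F$ be the tensor product of the pull-backs of the two kernels to $X_0\times X_1\times X_2$. Its support is $S\times_{X_1}S'$. The kernel of the composite is $q_*(F\otimes\oO_{X_1}(l))$, where $q$ is the projection to $X_0\times X_2$. For $l\gg0$, the sheaves $\hH^j(F)\otimes\oO_{X_1}(l)$ have no higher direct images and are globally generated relative to $q$. Hence their direct images are the cohomology sheaves of the kernel, and they have supports $q(\Supp\hH^j(F))$.
\end{proof}

\subsection{Balanced orbits}~\\

Fix $x\in X_0$. The iterates $S^j(x)$ lie alternately in $X_0$ and $X_1$, and $S^j(x)\subset S^{j+2}(x)$. The \emph{orbit} of $x$ is the pair of sets
$$
\Omega_0=\bigcup_{j\ge0}S^{2j}(x)\subset X_0,\qquad\Omega_1=\bigcup_{j\ge0}S^{2j+1}(x)\subset X_1.
$$
In other words, it is a connected component of the bipartite graph with the set of edges $S$. We do not claim that $\Omega_i$ is closed. Put
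$$
d_i=\max_j\dim S^{2j+i}(x).
$$
Since $k$ is uncountable, an irreducible variety is not a countable union of proper closed subsets. Therefore, any closed subset of $X_i$ contained in $\Omega_i$ has dimension at most $d_i$.

\begin{DEF}
The orbit is \emph{balanced} if, for $i=0,1$, we have $d_i\ge1$ and $\dim S(v)=d_i$, for all $v\in\Omega_{1-i}$.
\end{DEF}

The next lemma is an analogue of Ruzsa's covering lemma from additive combinatorics, with dimension in the place of cardinality.

\begin{LEM}\label{lem_cover}
Let $(\Omega_0,\Omega_1)$ be a balanced orbit and $Z\subset X_i$ a non-empty closed subset contained in $\Omega_i$. Let $V_1,\dots,V_N$ be the irreducible components of $S(Z)$ of dimension $d_{1-i}$. Then $Z$ is a union of closed subsets $Z_1,\dots,Z_N$ such that $Z_j\subset S(v)$, for all $v\in V_j$.
\end{LEM}

\begin{proof}
Put $Z_j=Z\cap\bigcap_{v\in V_j}S(v)$. The closed set $S(Z)$ lies in $\Omega_{1-i}$, hence its dimension is at most $d_{1-i}$. For $z\in Z$, the subset $S(z)\subset S(Z)$ has dimension exactly $d_{1-i}$. Therefore it contains some $V_j$, which means that $z\in Z_j$.
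\end{proof}

For an auto-equivalence of $\dD^b(X)$, we apply the above definitions to two copies $X_0$, $X_1$ of $X$.

\begin{PROP}\label{prop_balanced}
Let $\Phi\colon\dD^b(X^+)\to\dD^b(X)$ be a non-standard equivalence and let $a$, $b$ be as in (\ref{eq_ab}). Then some $\Psi\in\langle a,b\rangle$ has a balanced orbit.
\end{PROP}

\begin{proof}
Let $S$ be the support of $\Phi$. Define $R\subset X\times X$ by $R(x)=S(S(x))$. This is a closed, symmetric and reflexive relation. By Lemma \ref{lem_compose}, it is the support of $\Psi_1=b^l$, for a fixed $l\gg0$. By the same lemma, we can choose inductively integers $l_s$ such that
$$
\Psi_{s+1}=b^la^{l_s}\Psi_s
$$
has support $R^{s+1}$. We call $\bigcup_sR^s(x)$ the \emph{class} of $x$. The classes form a partition of $X$, and the function
$$
\delta(x)=\max_s\dim R^s(x)
$$
is constant on each class.

The set $N=\{x\in X\,|\,\dim R(x)\ge1\}$ is closed. It is non-empty. Indeed, by Lemma \ref{lem_standard}, there is $v\in X^+$ with $\dim S(v)\ge1$, and $R(x)\supset S(v)$, for any $x\in S(v)$. If $x\notin N$, then $R(x)=\{x\}$, by Lemma \ref{lem_standard} applied to $\Psi_1$. Hence $N=\{x\,|\,\delta(x)\ge1\}$. In particular, $N$ is a union of classes.

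Let $d\geq 1$ be the minimal value of $\delta$ on $N$. The closed sets
$$
N_s=\{x\in X\,|\,\dim R^s(x)\ge d\}
$$
form an increasing sequence with union $N$. As $k$ is uncountable, $N=N_s$, for some $s$.

Put $\Psi=\Psi_s$ and choose $x$ with $\delta(x)=d$. Both sets in the orbit of $x$ under the support $R^s$ of $\Psi$ are equal to the class of $x$, and $d_0=d_1=d$. Every point $v$ of this class lies in $N_s$ and has $\delta(v)=d$. Hence $\dim R^s(v)=d$, i.e. the orbit is balanced.
\end{proof}

\section{Ping-pong along a balanced orbit}\label{sec_pingpong}

Throughout this section $\Theta_0$, $\Theta_1$ are mutually inverse equivalences with support $S$ and a balanced orbit $(\Omega_0,\Omega_1)$. We define two functions on objects and show that a large twist followed by $\Theta_i$ preserves an inequality between them. This yields exponential growth along reduced words.

\subsection{The rank and the norm}~\\

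For $v\in X_{1-i}$, let $Q_v\in\dD^b(X_i)$ be the restriction of the kernel of $\Theta_i$ to $X_i\times\{v\}$. These objects form a family, and $\Supp Q_v=S(v)$. Denote by $\Theta_i^t\colon\dD^b(X_{1-i})\to\dD^b(X_i)$ the functor in the opposite direction with the same kernel as $\Theta_i$. Then $Q_v\simeq\Theta_i^t(\oO_v)$, and the projection formula gives
\begin{equation}\label{eq_transpose}
h(B\otimes\Theta_i(E))=h(\Theta_i^t(B)\otimes E).
\end{equation}

For $E\in\dD^b(X_i)$, we put
$$
r(E)=\max_V\,\rk_V(E),\qquad\|E\|=\max_{v\in\Omega_{1-i}}h(G\otimes Q_v\otimes E),
$$
where $V$ runs over irreducible closed subsets of $X_i$ of dimension $d_i$ contained in $\Omega_i$. Both maxima exist, since $h$ is integer-valued and bounded on families.

\begin{LEM}\label{lem_norm}
Let $\aA$ be a family on $X_i$. There exists a constant $C$ such that $h(\aA_t\otimes E)\le C\|E\|$, for all $E\in\dD^b(X_i)$ and all $t$ with $\Supp\aA_t\subset\Omega_i$.
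\end{LEM}

\begin{proof}
The sets $S(\Supp\aA_t)$ are the fibers of a closed subset of $X_{1-i}\times T$. Hence the numbers of their irreducible components are bounded by some $N\geq 1$. If $\Supp\aA_t\subset\Omega_i$, then Lemma \ref{lem_cover} provides points $v_1,\dots,v_N\in\Omega_{1-i}$, not necessarily distinct, with
$$
\Supp\aA_t\subset S(v_1)\cup\dots\cup S(v_N)=\Supp(Q_{v_1}\oplus\dots\oplus Q_{v_N}).
$$
We conclude by Lemma \ref{lem_dom}, applied to the families $\aA_t$ and $\bigoplus_jQ_{v_j}$ with base $T\times X_{1-i}^N$.
\end{proof}

\begin{PROP}\label{prop_step}
There exist constants $c,C>0$ such that, for $i=0,1$, all $E\in\dD^b(X_i)$ and $m\ne0$, object $E'=\Theta_i(E(m))$ satisfies
\begin{align}
\|E'\|&\le C|m|^{d_i}r(E)+C|m|^{d_i-1}\|E\|,\label{eq_upper}\\
r(E')&\ge c|m|^{d_i}r(E)-C|m|^{d_i-1}\|E\|.\label{eq_lower}
\end{align}
\end{PROP}

\begin{proof}
Consider the family $A_u=\Theta_i^t(G\otimes Q_u)$ on $X_i$, with parameter $u\in X_i$. By (\ref{eq_transpose}),
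$$
\|E'\|=\max_{u\in\Omega_i}h(A_u\otimes E(m)).
$$
For $u\in\Omega_i$, we have $\Supp A_u\subset S(S(u))\subset\Omega_i$. Thus Proposition \ref{prop_RR} applies to $A_u$ with $d=d_i$. In its notation, $\rho\le r(E)$ by the definition of $r$. Moreover, $\sigma$ is bounded by a fixed multiple of $\|E\|$, by Lemma \ref{lem_norm} for the family $G\otimes A_u$. This proves (\ref{eq_upper}).

Now choose $V\subset\Omega_i$ of dimension $d_i$ with $\rk_V(E)=r(E)$. Since $V$ is irreducible, Lemma \ref{lem_cover} gives an irreducible closed subset $V'\subset\Omega_{1-i}$ of dimension $d_{1-i}$ such that $V\subset S(v)$, for all $v\in V'$. For every such $v$, the set $V$ is a $d_i$-dimensional component of $\Supp Q_v$. Formula (\ref{eq_transpose}), Proposition \ref{prop_RR} for the family $Q_v$ and the definition of $\|E\|$ yield
$$
h(\oO_v\otimes E')=h(Q_v\otimes E(m))\ge c|m|^{d_i}r(E)-C|m|^{d_i-1}\|E\|.
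$$
The minimum of the left hand side over $v\in V'$ is $\rk_{V'}(E')$, which does not exceed $r(E')$. This proves (\ref{eq_lower}).
\end{proof}

\subsection{The free group}~\\

\begin{THM}\label{thm_pingpong}
Assume that $\Theta_0$ has a balanced orbit. Consider the auto-equivalences
$$
\alpha=(-)\otimes\oO_{X_0}(1),\qquad\beta=\Theta_1\circ((-)\otimes\oO_{X_1}(1))\circ\Theta_0
$$
of $\dD^b(X_0)$. For all $m\gg0$, functors $\alpha^m$ and $\beta^m$ generate a free group of rank two. Every element of this group which is not conjugate in it to a power of $\alpha^m$ or $\beta^m$ has positive entropy.
\end{THM}

\begin{proof}
Let $c$, $C$ be as in Proposition \ref{prop_step}. Put
$$
M=\max\{\|\oO_{X_0}\|,\,4C/c\},\qquad m_0=\max\{M,\,2CM/c,\,4/c\}.
$$
We say that an object $E$ of $\dD^b(X_0)$ or $\dD^b(X_1)$ is \emph{good} if $r(E)>0$ and $\|E\|\le Mr(E)$. Since $r(\oO_{X_0})=1$, sheaf $\oO_{X_0}$ is good.

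Let $E\in\dD^b(X_i)$ be good, $|m|\ge m_0$ and $E'=\Theta_i(E(m))$. Inequality (\ref{eq_lower}) gives
$$
r(E')\ge\Big(c-\frac{CM}{|m|}\Big)|m|^{d_i}r(E)\ge\frac c2|m|^{d_i}r(E)\ge2r(E).
$$
In the last step we use that $d_i\ge1$. Inequality (\ref{eq_upper}) then gives
$$
\|E'\|\le C\Big(1+\frac M{|m|}\Big)|m|^{d_i}r(E)\le2C|m|^{d_i}r(E)\le\frac{4C}c\,r(E')\le Mr(E').
$$
Thus $E'$ is good and its rank is at least twice that of $E$.

Consider a word
\begin{equation}\label{eq_word}
g=\beta^{m_{2s}}\alpha^{m_{2s-1}}\cdots\beta^{m_2}\alpha^{m_1},\qquad s\ge1,\quad|m_j|\ge m_0.
\end{equation}
It is the composite of $2s$ operations $E\mapsto\Theta_i(E(m_j))$, with $i$ alternating between $0$ and $1$. Hence $r(g^N\oO_{X_0})\ge4^{sN}$, for all $N\ge1$. By (\ref{eq_point}), there is a constant $C'$ such that
$$
4^{sN}\le r(g^N\oO_{X_0})\le C'h(G\otimes g^N\oO_{X_0})\le C'h(G\otimes g^NG).
$$
Formula (\ref{eq_ent}) shows that $\ent(g)\ge s\log4>0$. In particular, $g$ is not the identity.

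Let $m\ge m_0$. A non-empty reduced word in $\alpha^m$, $\beta^m$ is conjugate either to a word of the form (\ref{eq_word}) or to a non-zero power of one of the generators. The latter is not the identity either, because an ample line bundle has infinite order.
\end{proof}

\section{The alternative and its consequences}\label{sec_main}

We combine the results of Sections \ref{sec_supports} and \ref{sec_pingpong} to prove the main theorem. Then we apply it to groups of auto-equivalences, to flops and to entropy.

\subsection{Reconstruction and free subgroups}~\\

\begin{THM}\label{thm_main}
Let $\Phi\colon\dD^b(X^+)\to\dD^b(X)$ be a non-standard equivalence. Let $L$, $L^+$ be very ample line bundles on $X$, $X^+$ and let $a$, $b$ be as in (\ref{eq_ab}). There exists $\Psi\in\langle a,b\rangle$ such that, for all $m\gg0$, functors $a^m$ and $\Psi^{-1}a^m\Psi$ generate a free group $\Gamma$ of rank two. Every element of $\Gamma$ which is not conjugate in $\Gamma$ to a power of a generator has positive entropy.
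\end{THM}

\begin{proof}
Take $\Psi$ as in Proposition \ref{prop_balanced}. Apply Theorem \ref{thm_pingpong} to $X_0=X_1=X$, both polarised by $L$, and to $\Theta_0=\Psi$.
\end{proof}

The commutator subgroup $[\Gamma,\Gamma]$ is free of infinite rank and contains no conjugate of a non-zero power of a generator. Hence \emph{all its non-trivial elements have positive entropy}.

\begin{REM}\label{rem_field}
Theorem \ref{thm_main} holds over any algebraically closed field. Indeed, extend scalars to an uncountable algebraically closed field. By Lemma \ref{lem_standard}, $\Phi$ remains non-standard. Every word in $a$ and $b$ is defined over the original field, and its entropy does not change under the extension.
\end{REM}

\begin{COR}\label{cor_alternative}
Exactly one of the following holds for a smooth projective variety $X$.
\begin{itemize}
\item[(i)] For every smooth projective $X^+$, every equivalence $\dD^b(X^+)\to\dD^b(X)$ is standard.
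\item[(ii)] Two conjugates in $\Aut\dD^b(X)$ of a twist by a line bundle generate a free group of rank two.
\end{itemize}
\end{COR}

\begin{proof}
If (i) fails, then (ii) holds by Theorem \ref{thm_main}. If (i) holds, then all conjugates of a line bundle twist are line bundle twists, hence they commute.
\end{proof}

\begin{COR}\label{cor_tits}
Let $H\subset\Aut\dD^b(X)$ be a subgroup normalised by the twist by some ample line bundle, for example a normal subgroup.
\begin{itemize}
\item[(i)] Either $H$ consists of standard auto-equivalences, or it contains a non-abelian free group whose non-trivial elements have positive entropy.
\item[(ii)] If $k=\mathbb{C}$, then $H$ is virtually solvable or contains a non-abelian free group.
\end{itemize}
\end{COR}

\begin{proof}
After passing to a power, we may assume that $H$ is normalised by $a=(-)\otimes L$, with $L$ very ample. Let $\Phi\in H$ be non-standard and put $b=\Phi a\Phi^{-1}$. Both $a$ and $b$ lie in the group $H\langle a\rangle$, whose quotient by $H$ is cyclic. Hence $[\Gamma,\Gamma]\subset H$, for $\Gamma$ as in Theorem \ref{thm_main}. This proves (i). Statement (ii) follows from (i) and Lemma \ref{lem_std_tits}.
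\end{proof}

\subsection{Equivalences for flops}~\\

We say that an equivalence $\Phi\colon\dD^b(X^+)\to\dD^b(X)$ \emph{extends} a birational map $\varphi\colon X^+\dashrightarrow X$ \emph{over} a dense open subset $U\subset X$ if $\varphi$ maps an open subset $U^+\subset X^+$ isomorphically onto $U$ and the restriction of the kernel of $\Phi$ to $U^+\times X$ is a line bundle on the graph of $\varphi$.

\begin{COR}\label{cor_birational}
Let $\Phi$ extend over $U$ a birational map $\varphi$ which is not an isomorphism. Then $\langle a,b\rangle$ contains a free group of infinite rank whose non-trivial elements $g$ have positive entropy and satisfy $g(E)|_U\simeq E|_U$, functorially in $E\in\dD^b(X)$.
\end{COR}

\begin{proof}
If $\Phi$ were standard, its support would be the graph of an isomorphism that extends $\varphi|_{U^+}$. Hence Theorem \ref{thm_main} applies.

For $u\in U^+$, we have $S(u)=\{\varphi(u)\}$. By Lemma \ref{lem_standard}, also $S(\varphi(u))=\{u\}$. Thus the restriction of the kernel to $X^+\times U$ is the same line bundle $P$ on the graph, and $\Phi(E)|_U\simeq\varphi_*(E|_{U^+}\otimes P)$, for $E\in\dD^b(X^+)$. It follows that, for $E\in\dD^b(X)$,
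$$
a(E)|_U\simeq E|_U\otimes L|_U,\qquad b(E)|_U\simeq E|_U\otimes\varphi_*(L^+|_{U^+}).
$$
These two twists commute. Hence $[\Gamma,\Gamma]$ has the required properties.
\end{proof}

In the most familiar cases the auxiliary functor $\Psi$ is not needed.

\begin{COR}\label{cor_flop}
Let $f\colon X\to Y$ and $f^+\colon X^+\to Y$ be morphisms to a variety $Y$. Let $\Phi\colon\dD^b(X^+)\to\dD^b(X)$ be a non-standard equivalence whose support is contained in $X^+\times_YX$. Assume one of the following:
\begin{itemize}
\item[(i)] the support of $\Phi$ is equal to $X^+\times_YX$,
\item[(ii)] the fibers of $f$ and $f^+$ have dimension at most one.
\end{itemize}
Then $a^m$ and $b^m$ generate a free group of rank two, for all $m\gg0$.
\end{COR}

\begin{proof}
Put $X_0=X$, $X_1=X^+$ and $\Theta_0=\Phi^{-1}$. By Theorem \ref{thm_pingpong}, it suffices to find a balanced orbit. Choose $x\in X$ with $\dim S(x)\ge1$. Then $\dim S(v)\ge1$, for every point $v$ of the orbit of $x$. Indeed, otherwise Lemma \ref{lem_standard} would imply that the orbit consists of two points.

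The orbit is contained in the fibers of $f$ and $f^+$ over $f(x)$. In case (i), every set $S(v)$ is a whole fiber. In case (ii), $d_0=d_1=1$. In both cases the orbit is balanced.
\end{proof}

Case (i) includes the flop functor of \cite{BB}, whose kernel is $\oO_{X^+\times_YX}$, for every flop of smooth projective varieties for which it is an equivalence. We do not know whether $a^m$ and $b^m$ generate a free group for every non-standard $\Phi$ and $m\gg0$.

\subsection{Entropy and the action on cohomology}~\\

In this subsection $k=\mathbb{C}$. An equivalence $\Phi$ induces an isomorphism $\Phi^H$ of rational cohomology, given by the Mukai vector of its kernel \cite[Section 5.2]{Huy}. The conjecture of \cite{KT} predicts that $\ent(g)$ is the logarithm of the spectral radius of $g^H$.

\begin{COR}\label{cor_torelli}
Assume that there exists a non-standard equivalence $\Phi\colon\dD^b(X^+)\to\dD^b(X)$ such that one of the following holds:
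\begin{itemize}
\item[(i)] $X^+=X$ and $\Phi^H$ is the identity,
\item[(ii)] the support of $\Phi$ has dimension $n=\dim X$.
\end{itemize}
Then $\Aut\dD^b(X)$ contains a non-abelian free group which acts trivially on $H^*(X,\mathbb{Q})$ and whose non-trivial elements have positive entropy.
\end{COR}

\begin{proof}
In both cases $\Phi^H$ and its inverse preserve the filtration by the subspaces $H^{\ge j}$. In case (ii) this holds because $\dim X^+=n$ and the Mukai vectors of the two kernels lie in degrees at least $2n$. Hence $a^H-1$ and $b^H-1$ take $H^{\ge j}$ to $H^{\ge j+2}$, for all $j$. Therefore, the image of the free group $\Gamma\subset\langle a,b\rangle$ in $\textrm{GL}(H^*(X,\mathbb{Q}))$ is nilpotent. A sufficiently deep term of the lower central series of $\Gamma$ has the required properties.
\end{proof}

Condition (ii) holds for the equivalences given by flops of smooth threefolds \cite{Br}, by standard flops \cite{BO1} and by Mukai flops, cf. \cite{ADM}.

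\begin{COR}\label{cor_entropy}
Category $\dD^b(X)$ has an auto-equivalence of positive entropy if and only if it has a non-standard auto-equivalence or $X$ has an automorphism of positive topological entropy.
\end{COR}

\begin{proof}
For $\tau\in\Aut X$, Kikuta and Takahashi \cite{KT} proved that $\ent(\tau^*)$ equals the topological entropy of $\tau$. By the Gromov--Yomdin theorem, this is the logarithm of the spectral radius of $\tau^*$ on cohomology. Together with Theorem \ref{thm_main}, this proves that either condition is sufficient.

For the converse, we need to check that $g=\tau^*(-)\otimes P[l]$ has zero entropy, for a line bundle $P$ and an automorphism $\tau$ of zero topological entropy. Let $L$ be any very ample line bundle. Proposition \ref{prop_RR}, for the polarisation $L$, the constant family $G$ and $d=n$, and Lemma \ref{lem_dom} give a constant $C_L$ such that
$$
h(G\otimes E\otimes L^m)\le C_L|m|^nh(G\otimes E),\quad\textrm{for all }E\textrm{ and }m\ne0.
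$$
The N\'eron--Severi group is generated by finitely many very ample line bundles, and $h(G\otimes-)$ is bounded on $\Pic^0X$. Hence $h(G\otimes P')$ is bounded by a polynomial in the norm of $c_1(P')\in H^2(X,\mathbb{R})$, for $P'\in\Pic X$.

Up to a shift, $g^NG$ is a sum of $n+1$ line bundles. Their first Chern classes grow at most polynomially in $N$, since $\tau^*$ has spectral radius one. Thus $\ent(g)=0$.
\end{proof}

\appendix

\section{Large twists on a projective space}\label{app_P}

Let $d\ge1$. For $F\in\dD^b(\PP^d)$, we put $|F|=\sum_{i=0}^dh(F(i))$.

\begin{LEM}\label{lem_P}
There exists a constant $C$, depending only on $d$, such that
$$
\Big|\,h(F(m))-\binom{|m|+d}{d}\rk_{\PP^d}(F)\,\Big|\le C|m|^{d-1}|F|,
$$
for all $F\in\dD^b(\PP^d)$ and $m\ne0$.
\end{LEM}

\begin{proof}
By Beilinson's resolution of the diagonal \cite{Bei}, any $A\in\dD^b(\PP^d)$ is an iterated extension of the objects $R\Gamma(A(-i))\otimes\Omega^i_{\PP^d}(i)[i]$, for $0\le i\le d$. The bundles $\Omega^i_{\PP^d}(i)$ and their duals lie in the triangulated category generated by $\oO,\dots,\oO(d)$. By subadditivity of $h$, there is a constant $C_1$ such that
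\begin{equation}\label{eq_bilinear}
\max\{h(A\otimes F),\,h(A^\vee\otimes F)\}\le C_1|F|\sum_{i=0}^dh(A(-i)).
\end{equation}

Let $m>0$ and $N=\binom{m+d}d$. Let $U\subset\PP^d$ be the dense open set of points $y$ with $h(\oO_y\otimes F)=\rk_{\PP^d}(F)$. No non-zero form vanishes on $U$. Hence there is a set $Z\subset U$ of $N$ points such that the restriction $H^0(\oO(m))\to H^0(\oO_Z(m))$ is an isomorphism. We have $h(\oO_Z\otimes F)=N\rk_{\PP^d}(F)$.

Put $A=I_Z(m)$. For $0\le i\le d$, sheaf $A(-i)$ has no sections and $\oO(m-i)$ has no higher cohomology. Therefore,
$$
h(A(-i))=N-\dim H^0(\oO(m-i))\le C_2\,m^{d-1},
$$
with $C_2$ depending only on $d$. We tensor the exact triangles
$$
A\to\oO(m)\to\oO_Z\to A[1],\qquad\oO_Z[-d]\to\oO(-m)\to A^\vee\to\oO_Z[1-d]
$$
with $F$. In view of (\ref{eq_bilinear}), the first one proves the statement for $m$ and the second one for $-m$.
\end{proof}

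\section{Subgroups of standard auto-equivalences}\label{app_std}

The following fact is well known for groups of automorphisms, cf. \cite{CWZ}. We include the short argument.

\begin{LEM}\label{lem_std_tits}
Let $k=\mathbb{C}$. Any group of standard auto-equivalences of $\dD^b(X)$ is virtually solvable or contains a non-abelian free group.
\end{LEM}

\begin{proof}
Consider the class of groups all of whose subgroups are virtually solvable or contain a non-abelian free group. It contains abelian groups, finite groups and, by Tits' theorem \cite{Ti}, linear groups over $\mathbb{C}$. It is closed under extensions, because virtually solvable groups are closed under extensions and free subgroups of a quotient can be lifted.

The group of standard auto-equivalences is an extension of $\Aut X$ by the abelian group $\Pic X\times\mathbb{Z}$. The quotient $\Aut X/\Aut^0X$ acts on $H^2(X,\mathbb{R})$ with finite kernel \cite{Lie}. Finally, $\Aut^0X$ is a connected Lie group, hence the kernel of its adjoint representation is abelian.
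\end{proof}

\end{document}
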